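\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fj}{\mathfrak{j}}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Tor}{Tor}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[A classification of symbolic depth functions]{Primary Components of Powers of Ideals:\\ A Classification of Symbolic Depth Functions}
\author{Claude}
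\date{Autonomous unpublished manuscript}

\begin{abstract}
Given any field, we determine all functions $n\mapsto \depth R/I^{(n)}$, where $I$ is a homogeneous ideal in a polynomial ring $R$. Apart from the zero function, they are the bounded positive functions whose fibers are described by the solvability of linear systems that can be written down in logarithmic space. In particular they need not be asymptotically periodic, which answers a question of Nguyen and Trung: there is an ideal whose $n$th symbolic power is Cohen--Macaulay exactly when $n$ is prime. It also follows that no algorithm decides whether all symbolic powers of an ideal are Cohen--Macaulay. The same method classifies the sets of exponents $n$ for which the maximal ideal is associated to a sum of powers $I^n+J^n$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $K$ is an arbitrary field, $R$ is a standard graded polynomial ring in finitely many variables over $K$, and $\m$ is its homogeneous maximal ideal. For a homogeneous ideal $I\subsetneqq R$, the symbolic power $I^{(n)}$ is the intersection of the primary components of $I^n$ that belong to minimal primes of $I$. We study the function
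$$
n\longmapsto \depth R/I^{(n)} \qquad (n\ge 1),
$$
called the \textbf{symbolic depth function} of $I$. It is identically zero if $\dim R/I=0$, and everywhere positive otherwise.

Swanson and Walker~\cite{SW} build primary decompositions for the powers of a sum of ideals in disjoint variables out of filtrations of primary components for the two summands, and they apply this to the persistence of associated primes. One is led to ask how such filtrations can behave. The primes themselves are under control: by theorems of Brodmann~\cite{B1,B2}, both $\Ass(R/I^n)$ and $\depth R/I^n$ are constant for large $n$. Conversely, H\`a--Nguyen--Trung--Trung~\cite{HNTT} show that every eventually constant non-negative function is the depth function of the ordinary powers of some ideal.

Less is known about the minimal components, which are the only part of a primary decomposition that involves no choices. Nguyen and Trung~\cite{NT} prove that every asymptotically periodic positive function is a symbolic depth function. If $\bigoplus_n I^{(n)}$ is Noetherian, then the symbolic depth function of $I$ is asymptotically periodic. That algebra need not be Noetherian~\cite{Ro}, and the following problem was left open in~\cite{NT}; see also the survey~\cite{HT}.

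\begin{question}\label{ques:NT}
Is every symbolic depth function asymptotically periodic? If not, which functions occur?
\end{question}

We answer both parts. The answer involves a mild notion of computability. Integers are written in binary, and a computation depending on $n$ runs \textbf{in logarithmic space} if a Turing machine performs it on $O(\log(n+1))$ tape cells. Informally, one may store a fixed number of integers of size polynomial in $n$, and there is no limit on time.

\begin{definition}\label{def:linear}
A sequence of matrices $(T_n)_{n\ge1}$ over $K$ is \textbf{uniform} if all entries lie in one finite subset of $K$, the size of $T_n$ is bounded by a polynomial in $n$, and the $(i,j)$ entry of $T_n$ can be computed from $n,i,j$ in logarithmic space. Matrices are padded with zeros whenever convenient. A set $S\subseteq\Z_{>0}$ is \textbf{$K$-linear} if there are uniform sequences of matrices $T_n$ and column vectors $b_n$ with
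$$
S=\{n : \text{the system } T_n\xi=b_n \text{ has a solution over } K\}.
$$
\end{definition}

Our main result, proved in Section~\ref{sect:main}, is the following classification.

\begin{theorem}\label{thm:main}
For a function $\varphi\colon\Z_{>0}\to\Z_{>0}$ the following are equivalent.
\begin{enumerate}
\item There is a homogeneous ideal $I$ in a polynomial ring $R$ over $K$ such that $\depth R/I^{(n)}=\varphi(n)$ for all $n\ge1$.
\item The function $\varphi$ is bounded, and each fiber $\varphi^{-1}(j)$ is $K$-linear.
\end{enumerate}
When these hold, $I$ can be chosen primary to a prime generated by variables, with $\dim R/I=\max\varphi$.
\end{theorem}

\noindent No smaller dimension is possible. Already the systems of size $1\times1$ give a negative answer to the first part of Question~\ref{ques:NT}, and they recover the realization theorem of~\cite{NT}.

\begin{corollary}\label{cor:logspace}
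Every bounded function $\Z_{>0}\to\Z_{>0}$ computable in logarithmic space is a symbolic depth function over every field. For instance, there is a homogeneous primary ideal $I$ with $\dim R/I=2$ such that $R/I^{(n)}$ is Cohen--Macaulay if and only if $n$ is a prime number.
\end{corollary}

The construction is effective, which has a second consequence.

\begin{corollary}\label{cor:undecidable}
Let $K$ be $\mathbb{Q}$ or a finite field. For each property below, there is no algorithm that decides it from generators of a homogeneous primary ideal $I$ with $\dim R/I=2$:
\begin{enumerate}
\item $R/I^{(n)}$ is Cohen--Macaulay for all $n$;
\item the symbolic depth function of $I$ is eventually constant;
\item the symbolic depth function of $I$ is asymptotically periodic.
\end{enumerate}
\end{corollary}

Finally we return to sums of ideals and their associated primes. In disjoint variables, the associated primes of $I^n+J^n$ are determined by those of $I^n$ and $J^n$, through the tensor product formula used in~\cite{SW}. Once the variables overlap, persistence can fail in any $K$-linear pattern, even if the associated primes of $I^n$ and $J^n$ never change.

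\begin{theorem}\label{thm:sums}
A set $S\subseteq \Z_{>0}$ is $K$-linear if and only if there are homogeneous ideals $I,J$ in a polynomial ring $R$ over $K$ with
$$
S=\{n : \m\in\Ass(R/(I^n+J^n))\}.
$$
One can choose $I$ and $J$ so that $\Ass(R/I^n)$ and $\Ass(R/J^n)$ are independent of $n$.
\end{theorem}

\begin{remark}
Irregular asymptotic behavior is known for several neighboring invariants. The graded components of a local cohomology module can vanish in non-periodic patterns~\cite{CCHS}. The ideals $(x^n,y^n)$ in a hypersurface ring can have infinitely many associated primes in total~\cite{Ka,SS}. The regularity of symbolic powers need not be linearly bounded~\cite{Reg}. The idea of recording the steps of a counter machine by binomial relations, used in Lemma~\ref{lem:simulate}, comes from Mayr and Meyer~\cite{MM}. Here a single ideal handles all inputs, and the exponent $n$ supplies both the input and the memory.

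Solvability of linear systems is a standard complete problem in complexity theory, for the class $\mathrm{Mod}_p\mathrm{L}$ over $\mathbb{F}_p$~\cite{BDHM} and for $\mathrm{L}^{\mathrm{C}_=\mathrm{L}}$ over $\mathbb{Q}$~\cite{ABO}. We do not use these facts.
\end{remark}

\section{Preliminary Lemmas}

Lemmas~\ref{lem:boolean} and~\ref{lem:upper} give the necessity of $K$-linearity. For sufficiency, Lemmas~\ref{lem:counter} and~\ref{lem:simulate} rewrite a uniform linear system in terms of lattice points in a cube, and Lemma~\ref{lem:glue} places the resulting vector spaces in the top degrees of the quotients by the powers of one ideal.

\begin{lemma}\label{lem:boolean}
The $K$-linear sets are closed under complements, finite intersections and finite unions. Every set whose membership is decidable in logarithmic space is $K$-linear.
\end{lemma}

\begin{proof}
The system $T\xi=b$ has no solution if and only if the system $\eta T=0$, $\eta b=1$ has one. This handles complements. Block diagonal matrices handle intersections, and unions follow. For the last statement use the equation $0\cdot\xi=b_n$, where $b_n=0$ if $n$ is in the set and $b_n=1$ otherwise.
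\end{proof}

\begin{lemma}\label{lem:upper}
Let $I,J\subseteq R$ be homogeneous ideals, let $g$ be a non-zero form, and set $H_n=(I^n+J^n):g^n$. For every $i\ge0$, the set of $n$ with $\Tor_i^R(R/H_n,K)=0$ is $K$-linear.
\end{lemma}

\begin{proof}
Caviglia and Sbarra~\cite{CS} show, in every characteristic, that an ideal generated by forms of degree at most $a$ in $N\ge2$ variables has regularity at most $(2a)^{2^{N-2}}$. In fewer variables a polynomial bound is trivial. Apply this to the last two terms of
$$
0\to (R/H_n)(-n\deg g)\to R/(I^n+J^n)\to R/(I^n+J^n+(g^n))\to0 .
$$
We obtain an integer $e$, independent of $n$, such that $\Tor_i^R(R/H_n,K)$ vanishes in all degrees greater than $\delta=(n+1)^e$.

Next we describe membership in $H_n$ by linear equations. Let $f_1,\dots,f_\mu$ be forms generating $I$. For $\alpha\in\Z_{\ge0}^\mu$ let $\lambda(\alpha)$ be the largest $j$ with $\alpha_j>0$, and put $\lambda(0)=1$. Introduce unknown polynomials $F_\alpha$ for $|\alpha|\le n$, subject to
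$$
F_\alpha=\sum_{j\ge\lambda(\alpha)}f_jF_{\alpha+\mathbf e_j}\qquad(|\alpha|<n).
$$
Each non-zero index occurs exactly once on a right-hand side, so these equations give $F_0=\sum_{|\alpha|=n}f^\alpha F_\alpha$. Introduce unknowns $G_\beta$ in the same way for $J$. A polynomial $h$ of degree at most $\delta$ lies in $H_n$ if and only if these equations, together with
$$
h_0=h,\qquad h_{l+1}=gh_l\quad(0\le l<n),\qquad h_n=F_0+G_0,
$$
can be solved in polynomials of degree at most $\delta+n\deg g$.

Equate coefficients. The rows and columns of the resulting matrix are labelled by tuples of a bounded number of integers, each of size polynomial in $n$. Up to sign, each entry is $0$, $1$, or a coefficient of $g$ or of one of the chosen generators, and a comparison of the two labels tells which. So these matrices form a uniform sequence.

Let $(P_\bullet,\partial)$ be the Koszul complex on the variables of $R$. The module $\Tor_i^R(R/H_n,K)$ is zero exactly when
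$$
\mathcal Z=\{\xi\in (P_i)_{\le\delta}:\partial\xi\in H_nP_{i-1}\}
\quad\text{is contained in}\quad
\mathcal B=(\partial P_{i+1}+H_nP_i)_{\le\delta}.
$$
Applying the preceding description to each coordinate, we get uniform sequences of matrices $A,A',D,D'$ (we suppress $n$) such that
$$
\mathcal Z=\{\xi: A\xi+A'u=0\text{ for some }u\},\qquad
\mathcal B=\{\xi: D\xi+D'u'=0\text{ for some }u'\}.
$$
We claim that $\mathcal Z\subseteq\mathcal B$ if and only if there are matrices $Y,Y'$ with
\begin{equation}\label{eqn:matrix}
(D\ \ 0)+D'Y=Y'\,(A\ \ A').
\end{equation}
Given \eqref{eqn:matrix} and $(\xi,u)\in\ker(A\ \ A')$, take $u'=Y(\xi,u)$. Conversely, if $\mathcal Z\subseteq\mathcal B$, choose a suitable $u'$ for each member of a basis of $\ker(A\ \ A')$ and extend this choice to a linear map $Y$. The left side of \eqref{eqn:matrix} then vanishes on that kernel, so it factors through $(A\ \ A')$. This proves the claim. As \eqref{eqn:matrix} is a uniform linear system in the entries of $Y$ and $Y'$, we are done.
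\end{proof}

For $r\ge1$ let $C=\bigoplus_m C_m$ be the homogeneous coordinate ring of the Segre embedding of $(\mathbb P^1_K)^r$. We write $[0,m]^r$ for the set of \emph{lattice} points of the cube of side $m$. These points index a basis of $C_m$, and multiplication of basis elements is addition of points. The algebra $C$ is generated by the elements $y_\epsilon\in C_1$ indexed by the vertices $\epsilon\in\{0,1\}^r$, and its defining ideal is generated by quadrics. For a face $Z$ of the unit cube, possibly the whole cube, let $C^Z$ be the subalgebra generated by the $y_\epsilon$ with $\epsilon\in Z$. The lattice points of $mZ$ index a basis of $C^Z_m$.

Let $Q$ be a free $C$-module with a finite basis in degree $0$, whose members we call \emph{states}. Then $Q_m$ has a $K$-basis of symbols $[q,\alpha]$, where $q$ is a state and $\alpha\in[0,m]^r$.

\begin{definition}\label{def:cubical}
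A \textbf{rule} is a pair $(v,Z)$, where $v\in Q_1$ and $Z$ is a face of the unit cube. A \textbf{cubical system} consists of such a module $Q$, a finite set of rules, and a target $w\in Q_1$. For $m\ge1$ put
$$
U_m=\sum_{\text{rules }(v,Z)}C^Z_{m-1}\,v\ \subseteq Q_m,\qquad w_m=y_0^{m-1}w\in Q_m,
$$
where $y_0$ corresponds to the origin. The system \textbf{accepts} $n$ if $w_{3n}\in U_{3n}$.
\end{definition}

A \emph{counter machine} has finitely many states and $r$ counters, whose values form a point $\alpha\in[0,m]^r$. Its program does not depend on $m$. There are two halting states, $\mathsf{end}$ and $\mathsf{void}$. Every other state carries one instruction, of one of the following forms:
\begin{itemize}
\item if $\alpha_i>0$, subtract $1$ from $\alpha_i$ and go to state $q'$; otherwise go to state $q''$;
\item if $\alpha_i<m$, add $1$ to $\alpha_i$ and go to state $q'$; otherwise go to state $q''$.
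\end{itemize}
The next lemma is the classical simulation of tapes by counters (cf.~\cite{FMR}), in the form we need.

\begin{lemma}\label{lem:counter}
Let $f(m,\alpha)\in[0,m]^s\cup\{\bot\}$ be defined for $m\ge3$ and $\alpha\in[0,m]^s$, and suppose that it is computable in space $O(\log m)$. Then there is a counter machine which, started with counters $(\alpha,0,\dots,0)$, halts in state $\mathsf{void}$ if $f(m,\alpha)=\bot$, and otherwise halts in state $\mathsf{end}$ with counters $(f(m,\alpha),0,\dots,0)$.
\end{lemma}

\begin{proof}
Simple loops with spare counters allow the machine to set a counter to $0$ or $m$, to copy and compare values, to halve with remainder, and to add or subtract whenever the result lies in $[0,m]$. So it can compute $l=\lfloor\log_2(m+1)\rfloor$, and it can read the $j$th binary digit of a counter, with $j$ held in another counter. In a counter holding a number less than $2^l$ it can change any of the $l$ digits, by adding or subtracting a power of $2$.

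A tape of $O(\log m)=O(l)$ cells therefore fits into a bounded number of counters. The head position is kept in one more counter together with the state. The machine copies the digits of $m$ and $\alpha$ to this tape and follows the Turing machine for $f$ step by step. If the output is $\bot$, it goes to $\mathsf{void}$. Otherwise it rebuilds the output from its digits by doubling and adding, clears the remaining counters, and goes to $\mathsf{end}$.
\end{proof}

\begin{lemma}\label{lem:simulate}
Let $S$ be a $K$-linear set. For every sufficiently large $r$ there is a cubical system on the $r$-cube that accepts exactly the members of $S$.
\end{lemma}

\begin{proof}
Let $S$ be defined by $T_n\xi=b_n$. After padding, $T_n=(T_{ij})$ is square of size $\nu=(n+1)^e$ for a fixed $e$. Regard $b_n$ as column number $0$. Take a vector space with basis $\rho_i,\sigma_{ij}$, where $1\le i\le\nu$ and $0\le j\le\nu$. Put $\sigma_{\nu+1,j}=0$, and consider the vectors
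\begin{equation}\label{eqn:sparse}
\sigma_{ij}-T_{ij}\rho_i-\sigma_{i+1,j}\quad(\text{all }i,j),\qquad\qquad \sigma_{1j}\quad(j\ge1).
\end{equation}
Modulo the first family, the $\rho_i$ form a basis and $\sigma_{1j}$ is the $j$th column. Hence $n\in S$ if and only if $\sigma_{10}$ lies in the span of \eqref{eqn:sparse}.

Put $m=3n$. For a suitable fixed $s$, identify the basis vectors with distinct points of $[0,m]^s$: use one coordinate to tell $\sigma$ from $\rho$, and the others for the digits of $i-1$ and $j$ in base $n+1$. We do this so that $\sigma_{10}$ is the origin. Write $\langle\beta\rangle$ for the basis vector at the point $\beta$, and set $\langle\bot\rangle=0$. Apart from zero vectors, the list \eqref{eqn:sparse} is then a finite union of families of the form
\begin{equation}\label{eqn:family}
\sum_{h=1}^3c_h\,\langle f_h(m,\alpha)\rangle\qquad(\alpha\in[0,m]^s),
\end{equation}
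with constants $c_h\in K$ and functions $f_h$ as in Lemma~\ref{lem:counter}. Indeed, for each of the finitely many possible entries $c$ use the constants $1,-c,-1$. Let the three functions return the points $\sigma_{ij},\rho_i,\sigma_{i+1,j}$ if $\alpha$ is a point $\sigma_{ij}$ with $T_{ij}=c$, reading $\sigma_{\nu+1,j}$ as $\bot$. Let them all return $\bot$ in every other case, including when $3\nmid m$. One more family gives the $\sigma_{1j}$ with $j\ge 1$.

Choose a counter machine for each function that occurs. Give them the same number $r$ of counters by adding unused ones, and let them share the two halting states and no others. Let $Q$ be free on all their states. We choose rules so that $U_m$ is spanned by the following vectors:
\begin{enumerate}
\item[(a)] $[q,\alpha]-[\tilde q,\tilde\alpha]$, whenever one step leads from $(q,\alpha)$ to $(\tilde q,\tilde\alpha)$;
\item[(b)] $[\mathsf{void},\alpha]$, for all $\alpha\in[0,m]^r$;
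\item[(c)] $\sum_h c_h[q_h,(\alpha,0)]$, for each family \eqref{eqn:family} and all $\alpha\in[0,m]^s$, where $q_h$ is the initial state of the machine for $f_h$.
\end{enumerate}
For a state $q$ with a subtracting instruction on counter $i$, and for each vertex $\epsilon$ with $\epsilon_i=0$, take the two rules
$$
\bigl([q,\epsilon+\mathbf e_i]-[q',\epsilon],\ \text{the whole cube}\bigr),\qquad
\bigl([q,\epsilon]-[q'',\epsilon],\ \text{the face }\alpha_i=0\bigr).
$$
These give exactly the vectors (a) for $q$ with $\alpha_i>0$ and with $\alpha_i=0$, respectively. For an adding instruction, reflect the $i$th coordinate. For (b) take $[\mathsf{void},\epsilon]$ with the whole cube, for all $\epsilon$. For (c) let $Z$ be the face on which the last $r-s$ coordinates vanish, and take $(\sum_hc_h[q_h,\epsilon],Z)$ for all vertices $\epsilon\in Z$. The target is $w=[\mathsf{end},0]$.

The quotient of $Q_m$ by the vectors (a) has a basis indexed by the connected components of the graph of steps. A halting configuration has no successor and every other configuration has exactly one, so a component contains at most one halting configuration. Hence the vectors $[\mathsf{end},(\beta,0)]$ remain linearly independent modulo (a) and (b). Identify them with the $\langle\beta\rangle$. Modulo (a) and (b), the vectors (c) become the vectors \eqref{eqn:family}, and $w_m$ becomes $\sigma_{10}$. So $w_m\in U_m$ if and only if $n\in S$.
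\end{proof}

\begin{lemma}\label{lem:glue}
Let $(v_\tau)_{\tau\in\mathcal T}$ be a finite family spanning $Q_1$. Let $X$ be the set of variables $x_{\tau,\epsilon}$ and $z_\tau$, where $\tau\in\mathcal T$ and $\epsilon\in\{0,1\}^r$. There is an ideal $\fa\subseteq K[X]$, generated by cubic forms, such that the following hold for all $n\ge1$ and $m=3n$.
\begin{enumerate}
\item The ideal $\fa^n$ contains all forms of degree greater than $m$.
\item There are a vector space $N_m$ and an isomorphism $(K[X]/\fa^n)_m\cong N_m\oplus Q_m$ under which the monomials in the $x$-variables alone go into $N_m$,
$$
x_{\tau,\epsilon_1}\cdots x_{\tau,\epsilon_{m-1}}z_\tau\longmapsto y_{\epsilon_1}\cdots y_{\epsilon_{m-1}}v_\tau\in Q_m,
$$
and all other monomials go to zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fj\subseteq K[X]$ be generated by the products of two variables with different indices $\tau$, by the squares $z_\tau^2$, and, for each $\tau$, by the quadrics defining $C$ written in the variables $x_{\tau,\epsilon}$. Put $E=K[X]/\fj$. For $k\ge1$ we have
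$$
E_k=\bigoplus_{\tau\in\mathcal T}\bigl(C_k\oplus C_{k-1}z_\tau\bigr),
$$
and summands with different indices multiply to zero. Let $\Delta_k\subseteq\bigoplus_\tau C_k$ be the diagonal copy of $C_k$, and set $N_k=(\bigoplus_\tau C_k)/\Delta_k$. Let $F$ be the kernel of the surjection of graded $C$-modules
$$
\bigoplus_\tau Cz_\tau\longrightarrow Q_{\ge1},\qquad z_\tau\mapsto v_\tau .
$$
With $W_k=\Delta_k\oplus F_k$ we get $E_k/W_k\cong N_k\oplus Q_k$, and the monomials have the images described in~(2).

The module $F$ is generated in degrees at most $2$. Indeed, after splitting off the $K$-linear relations among the $v_\tau$, it is a direct sum of copies of the syzygy module of the generators $y_\epsilon$ of $C$. That module is generated by the Koszul syzygies and the syzygies coming from the defining quadrics. In $E$ we have $F\cdot F=0$, and the diagonal acts on $F$ through the $C$-module structure. Therefore
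$$
W_3^{\,n}=\Delta_{3n}\oplus C_{3n-3}F_3=W_{3n}.
$$
Also $W_3E_1\supseteq\Delta_3E_1=E_4$.

Let $V\subseteq K[X]_3$ be the preimage of $W_3$, and let $\fa$ be the ideal it generates. As $\fj$ is generated by quadrics, $V\cdot K[X]_1$ contains $\fj_4$. It also maps onto $E_4$, so it equals $K[X]_4$. By induction, $V^n\cdot K[X]_1=K[X]_{3n+1}$ for all $n\ge0$, which proves~(1). Moreover
$$
V^n\supseteq \fj_3V^{n-1}=\fj_2\cdot K[X]_1\cdot V^{n-1}=\fj_2\cdot K[X]_{3n-2}=\fj_{3n}.
$$
So $V^n$ is the full preimage of $W_{3n}$, which proves~(2).
\end{proof}

\section{Proofs of the Main Results}\label{sect:main}

The ideal $\fa$ of Lemma~\ref{lem:glue} depends on the vectors in the rules but not on their faces. We bring in the faces by rescaling variables and contracting.

\begin{lemma}\label{lem:realize}
Let $d\ge2$, and let $\mathcal S_2,\dots,\mathcal S_d$ be cubical systems on the same cube. There is a homogeneous ideal $I$ in a polynomial ring $R$ over $K$, primary to a prime generated by variables, such that $\dim R/I=d$ and
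$$
\depth R/I^{(n)}=\min\bigl(\{d\}\cup\{d-j+1:\mathcal S_j\text{ does not accept }n\}\bigr)\qquad\text{for all }n\ge1 .
$$
\end{lemma}

\begin{proof}
Mark the data of $\mathcal S_j$ with a superscript $j$, and put $Q=\bigoplus_jQ^j$ and $B=K[t_1,\dots,t_d]$. Let $\mathcal T$ consist of the following triples $\tau=(v_\tau,Z_\tau,c_\tau)$:
\begin{enumerate}
\item[(i)] $(v,Z,1)$, for each rule $(v,Z)$ of one of the systems;
\item[(ii)] $(w^j,\{0\},t_i)$, for $2\le i\le j\le d$;
\item[(iii)] $(v,\text{the whole cube},t_1)$, for $v$ in a basis of $Q_1$.
\end{enumerate}
Take $X$ and $\fa$ from Lemma~\ref{lem:glue}, and let $R=B[X]$. Define a $B$-algebra map $\theta\colon R\to R$ by
$$
\theta(z_\tau)=c_\tau z_\tau,\qquad
\theta(x_{\tau,\epsilon})=
\begin{cases}x_{\tau,\epsilon}&\text{if }\epsilon\in Z_\tau,\\ t_1x_{\tau,\epsilon}&\text{if }\epsilon\notin Z_\tau,\end{cases}
$$
and set $I=\theta^{-1}(\fa R)$. We attend to homogeneity at the end.

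Let $L$ be the fraction field of $B$. The map $\theta$ extends to an automorphism $\theta_L$ of $L[X]$ that preserves the maximal ideal $(X)$. Since $R/\fa^nR$ is free over $B$, we have $\fa^nL[X]\cap R=\fa^nR$. Hence $\theta^{-1}(\fa^nR)$ is the contraction to $R$ of the $(X)$-primary ideal $\bigl(\theta_L^{-1}(\fa L[X])\bigr)^n$. The case $n=1$ shows that $I$ is primary to $(X)R$ and that $IL[X]=\theta_L^{-1}(\fa L[X])$. As $R_{(X)}=L[X]_{(X)}$, it follows that
$$
I^{(n)}=\theta^{-1}(\fa^nR)\qquad\text{for all }n\ge 1.
$$

Thus $R/I^{(n)}$ is isomorphic to the $B$-submodule of $B\otimes_KK[X]/\fa^n$ generated by the images under $\theta$ of the monomials in $X$. This submodule is graded by the degree in $X$. Put $m=3n$. In degrees below $m$ it is free, and in degrees above $m$ it is zero. By Lemma~\ref{lem:glue}(2), in degree $m$ it is a direct sum $M'\oplus M$, with $M'\subseteq B\otimes N_m$ and $M\subseteq B\otimes Q_m$.

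The module $M'$ is generated by elements of $K[t_1]\otimes N_m$. By flatness it is extended from a finitely generated torsion-free $K[t_1]$-module, so it is free.

The module $M$ is generated by the elements $t_1^ac_\tau\, y_{\epsilon_1}\cdots y_{\epsilon_{m-1}}v_\tau$, where $a$ is the number of indices $k$ with $\epsilon_k\notin Z_\tau$. The triples (iii) contribute exactly $t_1BQ_m$, and this submodule contains every generator with $a>0$. Collecting the generators with $a=0$ from (i) and (ii), we find that $M=\bigoplus_{j=2}^d M^j$, where
$$
M^j=B\,U^j_m+(t_2,\dots,t_j)\,w^j_m+t_1B\,Q^j_m .
$$
If $\mathcal S_j$ accepts $n$, write $Q^j_m=U^j_m\oplus H$. Then $M^j=BU^j_m\oplus t_1BH$ is free. If not, write $Q^j_m=U^j_m\oplus Kw^j_m\oplus H$. Then
$$
M^j=BU^j_m\oplus(t_1,\dots,t_j)\,w^j_m\oplus t_1BH ,
$$
and the ideal $(t_1,\dots,t_j)$ has depth $d-j+1$ with respect to $(t_1,\dots,t_d)$. The variables $X$ are nilpotent on $R/I^{(n)}$, so the depth of this ring may be computed over $B$. This proves the formula.

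It remains to make $I$ homogeneous. Give each variable $u$ of $R$ the weight $\deg\theta(u)\in\{1,2\}$. Then $I$ is homogeneous for these weights, being the preimage of a homogeneous ideal under a graded map. Map $R$ to a standard graded copy $R'$ of itself by squaring the variables of weight $2$, all of which lie in $X$, and fixing the others. Then $IR'$ is homogeneous with radical $(X)R'$. Since $R'$ is a finite free $R$-module, $R'/I^{(n)}R'$ is, as a $B$-module, a direct sum of copies of $R/I^{(n)}$. In particular it is torsion-free over $B$, so $I^{(n)}R'$ is the contraction of the primary ideal $I^n(L\otimes_BR')$. Hence $IR'$ is primary, $(IR')^{(n)}=I^{(n)}R'$, and the depths are unchanged. We replace $I$ by $IR'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (1), and let $N=\dim R$. Then $\varphi\le N$. By~\cite{B1}, the set $\bigcup_n\Ass(R/I^n)$ is a finite set of homogeneous primes. Homogeneous prime avoidance gives a form $g$ that lies in all its members that are not minimal over $I$, and in no minimal prime of $I$. If all members are minimal we take $g=1$. Swanson's linear growth theorem~\cite{Sw} provides an integer $c$ such that each $I^n$ has an irredundant primary decomposition in which every component contains the $cn$th power of its radical. After replacing $g$ by $g^c$, we have
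$$
I^{(n)}=I^n:g^n\qquad\text{for all }n\ge1.
$$
For $1\le j\le N$, the Auslander--Buchsbaum formula shows that $\varphi(n)\ge j$ if and only if $\Tor^R_{N-j+1}(R/I^{(n)},K)=0$. By Lemma~\ref{lem:upper} with $J=0$, this condition defines a $K$-linear set. Lemma~\ref{lem:boolean} now gives~(2).

Assume (2), and let $d=\max\varphi$. If $d=1$, take $I=(x)\subseteq K[x,t]$. If $d\ge2$, Lemmas~\ref{lem:boolean} and~\ref{lem:simulate} give cubical systems $\mathcal S_2,\dots,\mathcal S_d$ on a common cube such that $\mathcal S_j$ accepts $n$ exactly when $\varphi(n)>d-j+1$. The minimum in Lemma~\ref{lem:realize} is then $\varphi(n)$. This proves (1) and the final assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:logspace}]
The first statement follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:boolean}. For the second, let $\varphi(n)=2$ if $n$ is prime and $\varphi(n)=1$ otherwise. Trial division computes $\varphi$ in logarithmic space.
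\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:undecidable}]
Given a Turing machine $\mathsf M$, put $\varphi(n)=1$ if $n=2^e$ and $\mathsf M$ halts on the empty input within $e$ steps, and put $\varphi(n)=2$ otherwise. From $\mathsf M$ one can write down a machine computing $\varphi$, together with an explicit logarithmic bound on its space. The constructions in Lemmas~\ref{lem:counter}, \ref{lem:simulate}, \ref{lem:glue} and~\ref{lem:realize} are algorithmic, the preimage $\theta^{-1}(\fa R)$ being computed by elimination. So from $\mathsf M$ we can compute generators of a homogeneous primary ideal $I$ with $\dim R/I=2$ and symbolic depth function $\varphi$.

If $\mathsf M$ never halts, then $\varphi$ is identically $2$ and all three properties hold. If $\mathsf M$ halts, then $\varphi^{-1}(1)$ is an infinite set with unbounded gaps, and all three fail. An algorithm for any one of them would therefore solve the halting problem.
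\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sums}]
With $N=\dim R$, the ideal $\m$ is associated to $I^n+J^n$ if and only if $\Tor_N^R(R/(I^n+J^n),K)\ne0$. This defines a $K$-linear set by Lemma~\ref{lem:upper} with $g=1$ and Lemma~\ref{lem:boolean}.

Conversely, let $S$ be $K$-linear, and choose a cubical system that accepts exactly the complement of $S$. Let $\mathcal T$ consist of its rules $\tau=(v_\tau,Z_\tau)$, an index $*$ with $(v_*,Z_*)=(w,\{0\})$, and auxiliary indices whose vectors form a basis of $Q_1$. Take $X$ and $\fa$ from Lemma~\ref{lem:glue}, and put $B=K[t]$, $R=B[X]$ and $I=\fa R$. Let $J_1$ be generated by
\begin{itemize}
\item the variables $x_{\tau,\epsilon}$, where $\tau$ is a rule or $*$, and $\epsilon\in Z_\tau$;
\item the variables $z_\tau$, where $\tau$ is a rule;
\item the monomial $tz_*$.
\end{itemize}
Put $J=J_1^3$. Every power of $I$ is primary to $(X)R$. Every power of $J$ is unmixed, since $J_1$ is generated by a regular sequence. So $\Ass(R/I^n)$ and $\Ass(R/J^n)$ do not depend on $n$.

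Let $m=3n$. The ideal $J^n=J_1^m$ is generated by monomials of degree $m$ in $X$. By Lemma~\ref{lem:glue}, their images in $B\otimes(N_m\oplus Q_m)$ generate the sum of $BU_m$, $tBw_m$, and the extension of a $K$-subspace of $N_m$. Therefore $R/(I^n+J^n)$ is the direct sum of a free $B$-module and
$$
BQ_m/(BU_m+tBw_m).
$$
This module has non-zero $t$-torsion if and only if $w_m\notin U_m$, that is, if and only if $n\in S$. As the variables $X$ act nilpotently, non-zero $t$-torsion is equivalent to $\m\in\Ass(R/(I^n+J^n))$.
\end{proof}

\begin{remark}
By Lemma~\ref{lem:realize} with $d=2$ and Theorem~\ref{thm:main}, the set accepted by a cubical system is $K$-linear. Together with Lemma~\ref{lem:simulate}, this shows that the $K$-linear sets are exactly the sets accepted by cubical systems. So both theorems can be stated without reference to Turing machines.
\end{remark}

\section{Some Concluding Examples}

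Our first example answers the first part of Question~\ref{ques:NT} using only Lemmas~\ref{lem:glue} and~\ref{lem:realize}.

\begin{example}\label{ex:two}
In this example $\dim R/I=2$, and
$$
\depth R/I^{(n)}=\begin{cases}2&\text{if $n$ is a power of $2$ (including $n=1$),}\\ 1&\text{otherwise.}\end{cases}
$$
Take $r=2$ and three states $p,p',q$. Abbreviate $[p,(a,b)]$ to $p(a,b)$, and likewise for the other states. The target is $p(1,1)$. The table lists six rules and the vectors they contribute to $U_m$, where $0\le a,b\le m-1$.
$$
\begin{array}{l|l|l}
v & Z & \text{vectors in } U_m\\ \hline
p(1,0)-p'(0,1) & \text{the square} & p(a+1,b)-p'(a,b+1)\\
p'(0,0)-p(0,1) & \text{the square} & p'(a,b)-p(a,b+1)\\
p(0,1)-q(0,1) & \text{the edge }\alpha_1=0 & p(0,b+1)-q(0,b+1)\\
q(0,1)-q(1,0) & \text{the square} & q(a,b+1)-q(a+1,b)\\
q(1,0)-p(1,0) & \text{the edge }\alpha_2=0 & q(a+1,0)-p(a+1,0)\\
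p(1,0) & \text{the vertex }(1,0) & p(m,0)
\end{array}
$$
Let $m=3n$. Modulo $U_m$ we have $p(1,1)\equiv p(0,3)\equiv q(0,3)\equiv q(3,0)\equiv p(3,0)$. In the same way $p(a,0)\equiv p(0,2a)\equiv p(2a,0)$ whenever $0<2a\le m$. So if $n$ is a power of $2$, then $p(1,1)\equiv p(m,0)\equiv0$ and the system accepts $n$.

For the converse, give $p(a,b)$, $p'(a,b)$ and $q(a,b)$ the weights $2a+b$, $2a+b+1$ and $a+b$, respectively. Let $\ell\colon Q_m\to K$ be the linear form that is $1$ on the basis vectors whose weight has the form $3\cdot2^e$, and $0$ on the others. It vanishes on the first five families, and $\ell(p(1,1))=1$. The vector $p(m,0)$ has weight $6n$. So if $n$ is not a power of $2$, then $\ell$ vanishes on $U_m$ and the system does not accept $n$.

Lemma~\ref{lem:realize} now gives the ideal, over every field. Here $\mathcal T$ has $6+1+12=19$ members, so $R$ has $2+5\cdot19=97$ variables.
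\end{example}

\begin{example}
The M\"obius function $\mu$ is computable in logarithmic space by trial division. Hence over every field there is a homogeneous primary ideal $I$ with $\dim R/I=3$ and
$$
\depth R/I^{(n)}=2+\mu(n)\qquad\text{for all }n\ge1.
$$
In the other direction, over $\mathbb{Q}$ or a finite field, Theorem~\ref{thm:main} and Gaussian elimination show that every symbolic depth function is computable in time polynomial in $n$.
\end{example}

\begin{example}
Let $\varphi_1,\dots,\varphi_k$ be positive symbolic depth functions over $K$, and let $\Phi\colon\Z_{>0}^k\to\Z_{>0}$ be any map. By Theorem~\ref{thm:main} and Lemma~\ref{lem:boolean}, $\Phi(\varphi_1,\dots,\varphi_k)$ is again a symbolic depth function over $K$. In particular, for every homogeneous ideal there is another one whose symbolic powers are Cohen--Macaulay for exactly the complementary set of exponents.
\end{example}

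The ideals of Lemma~\ref{lem:realize} are not radical. Condition (2) of Theorem~\ref{thm:main} is of course necessary for prime ideals too, but we do not know whether it is sufficient for them.

\end{document}
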